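\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{deff}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand\C{\mathbb C}
\newcommand\D{\mathbb D}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cN{\mathcal N}
\newcommand\cT{\mathcal T}
\newcommand\cV{\mathcal V}
\newcommand\Hbar{\overline H}
\newcommand\Uh{\widehat U}
\newcommand\xh{\widehat x}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title{Unfoldings of Parabolic Points and Local Connectivity of the Boundaries of Hyperbolic Components}
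\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\begin{abstract}
We determine which bounded hyperbolic components of the space of polynomials of degree $d$ have a locally connected boundary. They are exactly those in which no attracting cycle attracts more than one critical point. This proves a conjecture of Milnor for all these components, including the component of $z^d$ for every $d\geq3$. More precisely, suppose that a cycle attracts two critical points. Then for each root of unity of order at least $3$, local connectivity fails at uncountably many boundary parameters where this cycle is parabolic with that multiplier. The obstruction is read on the unfolding of the parabolic point: the Lavaurs transition sends a critical orbit into a pocket of the space of orbits, which it cannot leave without escaping to infinity or making the cycle repelling.
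\end{abstract}

{\footnotesize\noindent\textbf{Keywords} --- Polynomial dynamics, hyperbolic component, parabolic fixed point, unfoldings, Fatou coordinates, Lavaurs transition, local connectivity.
\par\noindent 2020 \textit{Mathematics Subject Classification}. 37F46, 37F44, 37F10.\par}

\section{Introduction}

The subject of this paper is the boundary of a hyperbolic component in the space $\PP_d\simeq\C^{d-1}$ of polynomials
$$
  f(z)=z^d+a_{d-2}z^{d-2}+\dots+a_1z+a_0.
$$
We consider the bounded components, in which every critical point is attracted by an attracting cycle in $\C$.

The question belongs to the study of singularities through their unfoldings. When a parabolic point is unfolded, orbits pass between the fixed points that have been separated. In the limit, this passage is a translation between Fatou coordinates, the \emph{Lavaurs transition} (\cite{La}, \cite{Do}, \cite{Sh}). It is a basic ingredient in the analytic classification of unfoldings, carried out in \cite{MRR} for holomorphic germs, and by Godin and Rousseau \cite{GR} and Rousseau \cite{Ro} for antiholomorphic germs. One motivation for the last two works is that the boundary of a hyperbolic component of odd period of a multicorn is made of parabolic parameters, arranged in finitely many real analytic arcs \cite{MNS}.

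The same transition accounts for much of the wild topology known in parameter spaces. Lavaurs \cite{La} used it to show that the cubic connectedness locus is not locally connected (see also \cite{EY}). Hubbard and Schleicher \cite{HS} used it to show that the multicorns are not path connected, and Inou and Mukherjee \cite{IM} to show that some of their parameter rays do not land. These results do not decide whether the boundary of a single component can be wild.

The components themselves are as simple as possible: each is a cell, parametrized by Blaschke products \cite{M2}. A component is of \emph{disjoint type} if each attracting cycle attracts only one critical point. Milnor \cite{M3} observed that such a component is semialgebraic. Supported by a cubic example, he conjectured that the boundary is never locally connected when some cycle attracts two critical points. Several results on these boundaries have been obtained since. Luo \cite{Lu} proved that the closure of the component of $z^d$ is not a manifold with boundary when $d\geq4$. Cao, Wang and Yin \cite{CWY} proved that, in families where the attracting cycles are kept superattracting, capture components are bounded by topological spheres. Gao, Wang and Wang \cite{GWW} proved that, for a component which is not of disjoint type, the set where the boundary \emph{is} locally connected has full Hausdorff dimension. We are not aware of an earlier proof of the conjecture, in general or for the component of $z^d$.

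We prove the conjecture for all bounded components in all degrees (Theorem~\ref{theo:dichotomy}):
\begin{quote}
\emph{The boundary of a bounded hyperbolic component of $\PP_d$ is locally connected if and only if the component is of disjoint type. The same holds for its closure.}
\end{quote}
We also locate points where local connectivity fails (Theorem~\ref{theo:main}). Unbounded components and rational maps are not treated.

The reason for the failure is the following. Take a boundary parameter where the attracting cycle has become parabolic, and where a critical orbit enters an attracting petal at a point $y$. In the unfolding, the Lavaurs transition with phase $\sigma$ carries $y$ to the point $\Phi^+(y)+\sigma$ of the repelling Fatou coordinate. In the closure of the component the cycle is not repelling, which means that $\Im\sigma\geq0$. Moreover, the critical orbit is bounded, so $\Phi^+(y)+\sigma$ avoids the escaping set. Now the escaping set contains periodic curves, and these can be chosen far from straight. Hence one of them bounds, together with a horizontal line, a bounded \emph{pocket}, and a critical orbit sent into the pocket cannot leave it. There is one pocket for each number $n$ of iterations in the transition. This gives infinitely many separate pieces of the closure, accumulating on the parabolic parameter.

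The idea of exploiting a curve that is not horizontal in an \'Ecalle cylinder comes from \cite{HS}. The main task here is to show that the pockets are occupied by the given component. We do it by an explicit path of hyperbolic polynomials, which starts at a parameter where only one critical orbit is infinite.

Section~\ref{sec:prelim} collects the known results that we use. In Section~\ref{sec:para} we find a convenient parabolic polynomial on the boundary and bring its unfolding to a prepared form. Section~\ref{sec:fatou} deals with Fatou coordinates and the Lavaurs transition. That material is classical, and we include proofs because we need uniform estimates for several petals. The pocket is constructed in Section~\ref{sec:orbits} and reached from inside the component in Section~\ref{sec:reach}. The theorems are proved in Section~\ref{sec:main}, and Section~\ref{sec:app} gives consequences.

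\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
\begin{itemize}
  \item $f^j$ is the $j$-th iterate of $f$, and $K(f)$ and $J(f)$ are the filled Julia set and the Julia set. A point \emph{escapes} if it is not in $K(f)$.
  \item Critical points are counted with multiplicity. A point $z$ \emph{lands} on $w$ if $f^j(z)=w$ for some $j\geq0$.
  \item The \emph{basin} of a parabolic cycle is the open set of points that converge to the cycle without landing on it.
  \item A set $X$ is \emph{locally connected at} $g\in X$ if, for each neighbourhood $\cV$ of $g$, the component of $g$ in $X\cap\cV$ is a neighbourhood of $g$ in $X$.
  \item $a\asymp b$ means that $a=O(b)$ and $b=O(a)$.
\end{itemize}

\subsection{Hyperbolic Components}
The set of $f\in\PP_d$ all of whose critical orbits are bounded is compact \cite{BH}, and the set of pairs $(f,z)$ with $z\in K(f)$ is closed. We call $f$ \emph{hyperbolic} if every critical point is attracted by an attracting cycle in $\C$. A \emph{bounded hyperbolic component} is a connected component of the open set of these polynomials. The list of the periods of the attracting cycles is constant on a component, and so is the number of critical points attracted by each cycle.

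\begin{theo}[see {\cite[\S\S8, 10, 11]{M1}}]\label{theo:fatou}
Every attracting cycle attracts a critical point. If its multiplier is nonzero, it attracts a critical point with infinite orbit. The immediate basin of each cycle of attracting petals contains a critical point with infinite orbit. Cremer cycles and boundaries of Siegel discs lie in the closure of the critical orbits.
\end{theo}

\begin{theo}[\cite{DH}, \cite{TY}]\label{theo:jordan}
If $J(f)$ is connected and each critical point in $J(f)$ has a finite orbit, then $J(f)$ is locally connected. In particular, the bounded Fatou components are Jordan domains.
\end{theo}

The next statement is the surjectivity in Milnor's parametrization of a hyperbolic component.

\begin{theo}[{\cite[\S5]{M2}}]\label{theo:model}
Let $f$ belong to a bounded hyperbolic component $H$, and let $\mathcal U$ be the finite set of Fatou components that meet a critical orbit. For each $U\in\mathcal U$, choose a Blaschke product $b_U$ with the same degree as $f|_U$ and with $b_U(0)=0$. Then $H$ contains a polynomial which, on the union of the corresponding Fatou components, is conformally conjugate to the map $(U,z)\mapsto(f(U),b_U(z))$ of $\mathcal U\times\D$.
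\end{theo}

\subsection{Continuation of Solutions}

\begin{lem}\label{lem:cont}
Let $\Xi$ be a continuous map from an open subset of $\C^d\times[0,1]$ to $\C^d$, holomorphic in the first variable. If $Z=\Xi^{-1}(0)$ is compact, then each connected component of $Z$ projects onto $[0,1]$.
\end{lem}
\begin{proof}
Each fibre of $Z\to[0,1]$ is a compact analytic set, hence finite. An isolated zero of a holomorphic map from $\C^d$ to $\C^d$ has positive local degree, so it survives small perturbations. The projection $Z\to[0,1]$ is therefore open, and every nonempty open and closed subset of $Z$ meets every fibre. A component of the compact set $Z$ is the intersection of the open and closed sets that contain it. By compactness, it meets every fibre too.
\end{proof}

We will apply the lemma to systems whose solutions are all hyperbolic polynomials. If a solution at $0$ lies in a component $H$, then so does some solution at $1$.

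\section{A Parabolic Point on the Boundary and Its Unfolding}\label{sec:para}

From now on, $H\subset\PP_d$ is a bounded hyperbolic component in which a cycle of period $\ell$ attracts at least two critical points. We also fix a primitive $q$-th root of unity $\lambda_0$, with $q\geq3$.

\subsection{Polynomials with One Infinite Critical Orbit}

\begin{lem}\label{lem:base}
The component $H$ contains a polynomial $f_0$, with critical points $c_1,\dots,c_{d-1}$ and a point $\alpha$ of period $\ell$, such that
\begin{enumerate}
  \item $0<|(f_0^\ell)'(\alpha)|<1$;
  \item $c_2$ lands on $\alpha$;
  \item each $c_i$ with $i\geq3$ lands on $\alpha$ or on a periodic critical point.
\end{enumerate}
\end{lem}
\begin{proof}
We use Theorem~\ref{theo:model}. Let $U_1\to\dots\to U_\ell\to U_1$ be the immediate basin of the given cycle. For a component $U$ not among these, on which the degree is $\delta$, take $b_U(z)=z^\delta$. Where the degree on $U_j$ is $1$, take the identity. On the remaining components $U_{j_1},\dots,U_{j_r}$, with $j_1<\dots<j_r$ and degrees $\delta_i\geq2$, take
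$$
  b_i(z)=z\left(\frac{z-a_i}{1-\overline{a_i}z}\right)^{\delta_i-1},\qquad a_i\in\D\setminus\{0\}.
$$
The map $b_i$ has $b_i'(0)\neq0$. Its critical points in $\D$ are the zero $a_i$, with multiplicity $\delta_i-2$, and one simple critical point whose critical value $v_i$ is nonzero. Choose $a_1=\frac12$ and $a_{i+1}=v_i$. Then $v_i$ is sent to $0$ by $b_{i+1}$ for $i<r$.

Hence every critical point lands on an attracting cycle, except the extra critical point of $b_r$, which we call $c_1$. The other attracting cycles contain critical points. The given cycle attracts a second critical point, which we call $c_2$.
\end{proof}

A \emph{marked polynomial} is a point $(c_1,\dots,c_{d-1},f(0),\alpha)$ with $\sum c_i=0$. It determines $f\in\PP_d$ through $f'=d\prod(z-c_i)$. Marked polynomials form a space $\C^d$, and we denote them by the same letter $f$.

Select one critical point in each superattracting cycle of $f_0$. For each $i\geq3$, the polynomial $f_0$ satisfies a relation
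\begin{equation}\label{eq:rel}
  f^{k_i}(c_i)=\alpha\qquad\text{or}\qquad f^{k_i}(c_i)=c_{j(i)},\qquad k_i\geq1,
\end{equation}
where $c_{j(i)}$ is one of the selected points, so that $j(j(i))=j(i)$. We also fix $k$ with $f_0^k(c_2)=\alpha$.

\begin{deff}
Let $\cS\subset\C^d$ be the algebraic set defined by the $d-2$ equations \eqref{eq:rel} and $f^\ell(\alpha)=\alpha$. On $\cS$ we set $\lambda=(f^\ell)'(\alpha)$.
\end{deff}

For $f\in\cS$, each $c_i$ with $i\geq3$ lands on $\alpha$ or on a superattracting cycle. Theorem~\ref{theo:fatou} then gives the following.

\begin{lem}\label{lem:onefree}
Let $f\in\cS$.
\begin{enumerate}
  \item If $0<|\lambda|<1$ and $c_2$ lands on $\alpha$ or on $c_1$, then $f$ is hyperbolic.
  \item If $\lambda=\lambda_0$ and $c_2$ lands on $\alpha$, then the cycle of $\alpha$ has a single cycle of attracting petals. Its immediate basin contains $c_1$, and its basin contains no other critical point.
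\end{enumerate}
\end{lem}

\subsection{The Parabolic Polynomial}

\begin{prop}\label{prop:gstar}
There exists $g_*\in\cS$ with $\lambda=\lambda_0$ and $g_*^k(c_2)=\alpha$ such that
\begin{enumerate}
  \item $g_*$ is a limit of points of $\cS$ that lie in $H$ and satisfy $f^k(c_2)=\alpha$ and $\lambda/\lambda_0\in(0,1)$;
  \item the point $\alpha$ has period $\ell$ and exactly $q$ attracting petals;
  \item $g_*$ is isolated among the points of $\cS$ with $\lambda=\lambda_0$ and $f^k(c_2)=\alpha$.
\end{enumerate}
\end{prop}
\begin{proof}
Given $r\in(0,1)$, join $\lambda(f_0)$ to $r\lambda_0$ by a path $\lambda_u$, $u\in[0,1]$, in $\D\setminus\{0\}$. Consider the $d$ equations
$$
  f\in\cS,\qquad f^k(c_2)=\alpha,\qquad\lambda(f)=\lambda_u.
$$
By Lemma~\ref{lem:onefree} all solutions are hyperbolic, so they form a compact set. Lemma~\ref{lem:cont} gives a solution in $H$ with $\lambda=r\lambda_0$. Let $g_*$ be a limit of such solutions as $r\to1$.

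As long as $\lambda\neq1$, the exact period of $\alpha$ is locally constant by the implicit function theorem, so it equals $\ell$. The number of petals follows from Lemma~\ref{lem:onefree}. By the same lemma, all polynomials of the algebraic set in point~3 have bounded critical orbits. This set is therefore compact, hence finite.
\end{proof}

\subsection{Prepared Form}

For $f$ in a small compact neighbourhood $\cN$ of $g_*$ in $\PP_d$, the point $\alpha$ continues to a periodic point $\alpha(f)$ with multiplier $\lambda(f)$. We set
$$
  G=G_f=f^{\ell q},\qquad \omega=\omega(f)=q^2\log\frac{\lambda(f)}{\lambda_0}.
$$

\begin{prop}[Prepared Form]
There is a local coordinate $z$ centred at $\alpha(f)$, depending holomorphically on $f\in\cN$, such that $W=-z^{-q}$ satisfies
\begin{equation}\label{eq:prep}
  W\circ G=e^{-\omega}\Big(W+1+\frac\kappa W+O(W^{-2})\Big).
\end{equation}
Here $\kappa$ is holomorphic in $f$ and the remainder is uniform.
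\end{prop}
\begin{proof}
We have $\lambda^j\neq1$ when $j<3q$ is not a multiple of $q$. For these $j$, polynomial changes of coordinate depending holomorphically on $f$ remove the monomials $z^{j+1}$ from $f^\ell$, hence from $G$. The coefficient of $z^{q+1}$ in $G$ is nonzero, because $g_*$ has exactly $q$ petals. After a scaling,
$G(z)=e^{\omega/q}z\big(1+\tfrac1qz^q+bz^{2q}+O(z^{3q})\big)$.
Raising to the power $-q$ gives \eqref{eq:prep}.
\end{proof}

We identify a point near $\alpha$ with its coordinate $z$, and we write $G^{-1}$ for the local inverse of $G$ that fixes $\alpha$. Fix $R_0$ so large that $G^{\pm1}$ are defined for $|W|>R_0/2$, and that there the terms $\kappa/W+O(W^{-2})$ have modulus at most $\frac14$. Let
$$
  \cA=\{z\neq0\mid\Re W+|\Im W|\geq R_0\}\cup\{0\}.
$$

\begin{lem}\label{lem:radial}
\begin{enumerate}
  \item If $\omega(f)$ is real and $\omega(f)\leq0$, then $G(\cA)\subset\cA$ and all $G$-orbits in $\cA$ converge to $\alpha$.
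  \item A compact subset of the parabolic basin of $g_*$ lies in the basin of the cycle of $\alpha(f)$, for all $f$ close enough to $g_*$ with $\omega(f)$ real and $\omega(f)\leq0$.
\end{enumerate}
\end{lem}
\begin{proof}
The function $\Re W+|\Im W|$ is positively homogeneous and $e^{-\omega}\geq1$. By \eqref{eq:prep}, $G$ increases this function by at least $\frac12$ on $\cA\setminus\{0\}$. This proves point~1. Each point of the parabolic basin of $g_*$ has an iterate in the interior of $\cA\setminus\{0\}$, and this is an open condition on the point and on $f$. This proves point~2.
\end{proof}

\section{Fatou Coordinates}\label{sec:fatou}

We fix a sector in the $z$-plane on which $W$ is a coordinate with $-2\pi<\arg W<\pi$, and we use this determination in $\log W$. The sector contains the two half-planes
\begin{align*}
  \Pi^+&=\{\Re W>R_0,\ |\arg W|<\tfrac\pi2\},\\
  \Pi^-&=\{\Re W<-R_0,\ |\arg W+\pi|<\tfrac\pi2\}.
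\end{align*}

\subsection{Parabolic Parameters}\label{sec:fatou0}

Let $g\in\cN$ with $\omega(g)=0$. Then $G$ increases $\Re W$ by at least $\frac12$ on $\Pi^+$, and $G^{-1}$ decreases it by at least $\frac12$ on $\Pi^-$. Also, $G$ increases $W-\kappa\log W$ by $1+O(W^{-2})$. Summing the errors along orbits gives the usual Fatou coordinates $\Phi_g^\pm$ on $\Pi^\pm$. They satisfy $\Phi_g^\pm\circ G=\Phi_g^\pm+1$, and we normalize them by
\begin{equation}\label{eq:fatou}
\begin{aligned}
  \Phi_g^+&=W-\kappa\log W+2\pi i\kappa+O(1/|\Re W|),\\
  \Phi_g^-&=W-\kappa\log W+O(1/|\Re W|).
\end{aligned}
\end{equation}
In particular, uniformly in $g$ and in $W$ in a compact subset of $\Pi^\pm$,
\begin{equation}\label{eq:orbit0}
  G^{\pm j}(W)=\pm j+O(\log j)\qquad(j\geq2).
\end{equation}

The inverse of $\Phi_g^-$ extends to an entire function $\Psi_g$, with values in the dynamical plane, such that
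$$
  \Psi_g(\zeta+1)=G(\Psi_g(\zeta)),\qquad\Psi_g\circ\Phi_g^-=\mathrm{id}.
$$
For $\zeta$ large in the sector
$$
  \Sigma=\{|\arg(-\zeta)|\leq2\pi/5\},
$$
the point $\Psi_g(\zeta)$ lies in $\Pi^-$, has coordinate $W=\zeta+O(\log|\zeta|)$, and satisfies $\Phi_g^-(\Psi_g(\zeta))=\zeta$. The maps $\Phi_g^\pm$ and $\Psi_g$ depend continuously on $g$.

\subsection{Time Coordinate}

For $\omega\neq0$ we set
$$
  \Theta=\Theta(f)=\frac{2\pi i}{\omega}.
$$
Then $|\lambda|<1$ if and only if $\Im\Theta<0$, and $|\lambda|=1$ if and only if $\Theta$ is real.

Fix $M\geq1$, and suppose that $|\Im\Theta|\leq M$ and that $\Re\Theta$ is large. In this subsection, the constants may depend on $M$. We introduce the \emph{time} $t$ by
$$
  W(t)=\frac{1-e^{-\omega t}}{e^\omega-1}=(1+O(\omega))\,\frac\Theta\pi\,e^{-i\pi t/\Theta}\sin\frac{\pi t}\Theta .
$$
Let $m=m(t)=\min(\Re t,\Re\Theta-\Re t)$ and
$$
  \cT=\{t\mid m(t)\geq R_1,\ |\Im t|\leq m(t)/10\},
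$$
where $R_1$ is large compared with $M$ and $R_0$. The second formula for $W(t)$ shows that, within distance $2$ of $\cT$,
\begin{equation}\label{eq:sizes}
  |W|\asymp m,\qquad|e^{\omega t}|\asymp1,\qquad\omega=O(1/m).
\end{equation}
It also shows that $\arg W(t)$ has a continuous determination in $(-2\pi,\pi)$, so that $W(t)$ defines a point of our sector. Let $\omega\to0$. If $t$ stays bounded, then $W(t)-t\to0$ and $W(t)\in\Pi^+$. If $t-\Theta$ stays bounded, then $W(t)-(t-\Theta)\to0$ and $W(t)\in\Pi^-$.

We correct the time by setting
$$
  T(t)=t-\kappa L(t),\qquad L(t)=\log W(t)+\omega t+e^{\omega t}=O(\log m).
$$

\begin{lem}\label{lem:step}
For $t\in\cT$ we have $G^{\pm1}(W(t))=W(t')$, where
$$
  t'=t\pm1+O(1/m),\qquad T(t')=T(t)\pm1+O(1/m^2).
$$
\end{lem}
\begin{proof}
Let $s=e^{-\omega t}=1-(e^\omega-1)W$. By \eqref{eq:prep},
$$
  s\circ G=e^{-\omega}\Big(s-(e^\omega-1)\Big(\frac\kappa W+O(W^{-2})\Big)\Big).
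$$
Taking logarithms and using \eqref{eq:sizes}, we get $t'=t+1+\kappa/(sW)+O(m^{-2})$ for $G$. On the other hand,
$$
  \frac{dL}{dt}=\frac\omega{s(1-s)}=\frac1{sW}+O(m^{-2}),\qquad\frac{d^2L}{dt^2}=O(m^{-2}).
$$
Hence $L(t')-L(t)=1/(sW)+O(m^{-2})$, which proves the lemma for $G$. For $G^{-1}$, the same computation gives $t'=t-1+O(1/m)$, and we apply the estimate for $G$ at $t'$.
\end{proof}

\begin{lem}\label{lem:transit}
Let $Q^\pm\subset\Pi^\pm$ be compact. There is a constant $C$ such that the following holds for each large integer $j_0$, as soon as $\Re\Theta$ is large enough in terms of $j_0$. Let $W\in Q^\pm$, let $j_0\leq j\leq\Re\Theta-j_0$, and put $\mu_j=\min(j,\Re\Theta-j)$. Then $G^{\pm j}(W)$ is defined and equals $W(t_j)$ for some $t_j\in\cT$, with
$$
  |t_j-j|\leq C\log\mu_j\quad(\text{sign }+),\qquad
  |t_j-(\Theta-j)|\leq C\log\mu_j\quad(\text{sign }-).
$$
Moreover,
\begin{equation}\label{eq:sum}
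  T(t_j)-T(t_{j_0})=\pm(j-j_0)+O(1/j_0).
\end{equation}
\end{lem}
\begin{proof}
We treat the sign $+$, the other being identical. By \eqref{eq:orbit0}, and by continuity as $\omega\to0$, we have $t_{j_0}=j_0+O(\log j_0)$ with a constant independent of $j_0$.

Suppose that the bound holds for the indices $j_0\leq i<j$. If $j_0$ is large in terms of $C$, then $t_i\in\cT$ and $m(t_i)\asymp\mu_i$, with constants independent of $C$. Lemma~\ref{lem:step} defines $t_j$, with $m(t_j)\asymp\mu_j$. It also gives \eqref{eq:sum}, since $\sum\mu_i^{-2}=O(1/j_0)$. Consequently
$$
  |t_j-j|\leq|t_{j_0}-j_0|+|\kappa|\big(|L(t_j)|+|L(t_{j_0})|\big)+O(1)\leq C_1\log\mu_j,
$$
where $C_1$ depends on neither $C$ nor $j_0$. The induction closes with $C=C_1$.
\end{proof}

\subsection{The Lavaurs Transition}

\begin{prop}[Lavaurs Transition]\label{prop:lavaurs}
Let $f_i\to g$ in $\cN$, and let $n_i\to\infty$ be integers such that $n_i-\Theta(f_i)\to\sigma\in\C$. If $W_i\to W\in\Pi^+$, then
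$$
  G_{f_i}^{\,n_i}(W_i)\longrightarrow\Psi_g\big(\Phi_g^+(W)+\sigma\big).
$$
\end{prop}
\begin{proof}
Note that $\omega(g)=0$. Take an integer $M>|\sigma|+1$, a large $j_0$, and $j_1=j_0+M$. Apply Lemma~\ref{lem:transit} to $f_i$ and $W_i$, with $j=n_i-j_1$. Then $t_j-\Theta=-j_0+O(\log j_0)$. Along a subsequence, $G_{f_i}^{\,j}(W_i)$ therefore converges to a point $W'\in\Pi^-$ with $\Re W'\leq-j_0/2$.

As $i\to\infty$, the quantity $\omega t+e^{\omega t}$ tends to $1$ at $t_{j_0}$, and to $2\pi i+1$ at $t_j$. So \eqref{eq:fatou} gives
\begin{align*}
  \lim T(t_{j_0})&=\Phi_g^+(W)+j_0-2\pi i\kappa-\kappa+O(1/j_0),\\
  \lim\big(T(t_j)-\Theta\big)&=\Phi_g^-(W')-2\pi i\kappa-\kappa+O(1/j_0).
\end{align*}
By \eqref{eq:sum}, we obtain $\Phi_g^-(W')+j_1=\Phi_g^+(W)+\sigma+O(1/j_0)$. Thus the sequence $G_{f_i}^{\,n_i}(W_i)$ is bounded, and each of its limit points has the form
$$
  G_g^{\,j_1}(W')=\Psi_g\big(\Phi_g^+(W)+\sigma+O(1/j_0)\big).
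$$
We conclude by letting $j_0\to\infty$.
\end{proof}

\section{A Pocket in the Space of Orbits}\label{sec:orbits}

In this section the polynomial is $g_*$, and $\Psi=\Psi_{g_*}$. Since $\Psi(\zeta+1)=G(\Psi(\zeta))$, the preimages by $\Psi$ of the parabolic basin and of the escaping set are invariant under translation by $\Z$. The second one is not empty, by Liouville's theorem.

\subsection{Geometry of the Parabolic Basin}

If $|\Im\zeta|$ is large, some integer translate $\zeta'$ of $\zeta$ has $\Re\zeta'=-\frac12|\Im\zeta|+O(1)$. Then $\zeta'\in\Sigma$ and $\Psi(\zeta')\in\cA\setminus\{0\}$. Hence there is $C_0>0$ such that
\begin{equation}\label{eq:sepals}
  \Psi(\zeta)\text{ lies in the parabolic basin whenever }|\Im\zeta|\geq C_0.
\end{equation}
Let $\Uh$ be the component of the preimage of the basin that contains $\{\Im\zeta\leq-C_0\}$. It satisfies $\Uh+1=\Uh$. Its boundary is a nonempty $\Z$-invariant closed subset of the strip $|\Im\zeta|\leq C_0$, so we can define
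$$
  h_0=\min\{\Im\zeta\mid\zeta\in\partial\Uh\}.
$$
Then $\Uh$ contains the half-plane $\{\Im\zeta<h_0\}$.

\begin{lem}\label{lem:high}
There exists $\xh\in\Uh$, with $\Im\xh>h_0$, such that $\Psi(\xh)$ lands on $c_1$.
\end{lem}
\begin{proof}
Let $U$ be the Fatou component that contains $\Psi(\Uh)$. It is invariant under $G$, and it belongs to the immediate basin of the parabolic cycle. By Lemma~\ref{lem:onefree}, some point $c'\in U$ lands on $c_1$, and $G|_U$ has degree at least $2$. By Theorem~\ref{theo:jordan}, $U$ is a Jordan domain. So the Riemann map conjugates $G|_{\overline U}$ to a Blaschke product on $\overline\D$.

The Julia set of this Blaschke product is the whole circle. Otherwise, all the points of an arc of $\partial U$ would converge to $\alpha$, whereas a point of $J(g_*)$ converges to $\alpha$ only if it lands on it. It follows that the iterated preimages in $\overline U$ of $c'$, and those of $\alpha$, accumulate at every point of $\partial U$.

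Let $b\in\partial\Uh$. After an integer translation, $\Psi$ is injective near $b$. Since $U$ is a Jordan domain, the point $\Psi(b)\in\partial U$ has arbitrarily small neighbourhoods whose intersection with $U$ is connected. So the local inverse of $\Psi$ sends $U$ into $\Uh$ and $\partial U$ into $\partial\Uh$. Therefore $b$ is accumulated by points of $\Uh$ whose images land on $c_1$. It is also accumulated by points of $\partial\Uh$ whose images land on $\alpha$ under $G$.

It remains to find $b\in\partial\Uh$ with $\Im b>h_0$. If there is none, then some point $b'$ on the line $\Im\zeta=h_0$ satisfies $\Psi(b')=\alpha$, after an integer translation. The half-plane below $b'$ is mapped into $K(g_*)$. Hence $K(g_*)$ contains a small open sector with vertex $\alpha$ and opening larger than $2\pi/3$. Since $q\geq3$, this sector contains one of the $q$ repelling directions.

But escaping points accumulate at $\alpha$ tangentially to each repelling direction. Indeed, if $\Psi(e)$ escapes, then the points $\Psi(e-j)$ do so along one direction as $j\to\infty$, and $g_*^\ell$ permutes the directions cyclically. This is a contradiction.
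\end{proof}

\subsection{Geometry of the Escaping Set}

The argument of the next lemma is used in \cite{EL} for the landing of periodic rays.

\begin{lem}\label{lem:periodic}
If $\Psi(e)$ escapes, then there are an integer $p\geq1$ and a path from $e$ to $e+p$ whose image by $\Psi$ lies in the escaping set.
\end{lem}
\begin{proof}
Let $v$ be the composition of the Green function of $K(g_*)$ with $\Psi$. It is continuous, nonnegative and subharmonic. It vanishes for $|\Im\zeta|\geq C_0$ by \eqref{eq:sepals}, and $v(\zeta+1)=d^{\ell q}v(\zeta)$.

Transport $v$ by $w=\exp(\pi\zeta/2C_0)$ from the strip $|\Im\zeta|\leq C_0$ to the right half-plane, and extend it by zero. We get a continuous nonnegative subharmonic function on $\C$ with polynomial growth. By the Denjoy--Carleman--Ahlfors theorem \cite[Chapter~8]{Ha}, the set where such a function is positive has finitely many components. Translation by $1$ permutes the components of $\{v>0\}$, so the component of $e$ is invariant under some translation by $p\geq1$.
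\end{proof}

\begin{prop}[Pocket]\label{prop:pocket}
There exist a real number $h$, a bounded open set $D\subset\{\Im\zeta>h\}$, a compact set $E$ and a point $x\in\Pi^-$ with the following properties.
\begin{enumerate}
  \item $\partial D\subset E\cup\{\Im\zeta=h\}$, and all points of $\Psi(E)$ escape.
  \item $\Phi^-_{g_*}(x)\in D$.
  \item $g_*^\nu(x)=c_1$ and $(g_*^\nu)'(x)\neq0$ for some $\nu\geq0$.
  \item There is a path $\gamma$ from $\alpha$ to $x$ in $\Pi^-\cup\{\alpha\}$ that begins with an arc in $\cA$, and such that $\gamma\setminus\{\alpha\}$ lies in the parabolic basin.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\xh$ from Lemma~\ref{lem:high}. Join it to infinity by a path in $\Uh$ that ends with a ray of direction $e^{-2\pi i/3}$. After translating $\xh$ and the path by a large negative integer, the path lies far out in $\Sigma$. Its image by $\Psi$, completed by $\alpha$, is the path $\gamma$, and $x=\Psi(\xh)$. Along the ray, $\Re W+|\Im W|\to+\infty$, which gives point~4. Point~3 holds for the first time $\nu$ at which $x$ reaches $c_1$, because the basin contains no other critical point.

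The boundary of $\Uh$ is mapped into $J(g_*)$ and has a point of height $h_0<\Im\xh$. Since $\Psi$ is open, there is a point $e$ such that $\Psi(e)$ escapes and $h:=\Im e<\Im\xh$. Let $\rho_0$ be the path from $e$ to $e+p$ given by Lemma~\ref{lem:periodic}, and let $\rho=\rho_0+p\Z$. Let $D$ be the component of $\{\Im\zeta>h\}\setminus\rho$ that contains $\xh$, and let $E=\partial D\cap\rho$. Points~1 and~2 are clear. We only have to show that $D$ is bounded.

The curve $\rho$ separates the two ends $\Im\zeta\to\pm\infty$. The set $\Uh$ is connected, avoids $\rho$ and contains a lower half-plane. Hence $D$ lies in the lower component of $\C\setminus\rho$, and $\Im\zeta$ is bounded on $D$.

Let $e_1$ be a highest point of $\rho_0$. Consider the path formed by the vertical ray going down from $e$, the part of $\rho_0$ between $e$ and $e_1$, and the vertical ray going up from $e_1$. It runs from $-i\infty$ to $+i\infty$ within a vertical strip. Neither this path nor any of its translates by $p\Z$ meets $D$. So $\Re\zeta$ is bounded on $D$ as well.
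\end{proof}

\section{Reaching the Pocket from the Component}\label{sec:reach}

\subsection{Choice of the Constants}

For a marked polynomial $f$ near $g_*$, let $y(f)$ be the point $f^k(c_2)$, read in the coordinate $z$. Thus $y(g_*)=0$. By point~3 of Proposition~\ref{prop:pocket}, the point $x$ continues to a point $x_f$, holomorphic in $f$, with $f^\nu(x_f)=c_1$. Let $\gamma_f(u)$, $u\in[0,1]$, be the path $\gamma$ followed by the segment from $x$ to $x_f$, both read in the coordinate $z$. It is holomorphic in $f$ for each $u$, and $\gamma_f(0)=0$.

We choose a closed ball $\cB\subset\C^d$ centred at $g_*$, so small that the following properties hold for $f\in\cB$.
\begin{description}
  \item[(B1)] If $f\in\cS$ and $\omega(f)=y(f)=0$, then $f=g_*$.
  \item[(B2)] The path $\gamma_f$ lies in $\Pi^-\cup\{0\}$.
  \item[(B3)] If $\omega(f)$ is real and $\omega(f)\leq0$, then $c_1$ and $\gamma_f\setminus\{0\}$ lie in the basin of the cycle of $\alpha(f)$.
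  \item[(B4)] If $\omega(f)=0$, then $\Phi_f^-(x_f)\in D$ and all points of $\Psi_f(E)$ escape.
\end{description}
This is possible by Proposition~\ref{prop:gstar}, Lemma~\ref{lem:radial}, Proposition~\ref{prop:pocket}, and the continuity of $\Phi_f^-$ and $\Psi_f$. By (B1), there exists $r_0>0$ such that
\begin{equation}\label{eq:r0}
  \max\big(|\omega(f)|,|y(f)|\big)\geq r_0\qquad\text{for all }f\in\cS\cap\partial\cB.
\end{equation}

Apply Lemma~\ref{lem:transit} with $M=1$ and $Q^-=\{x_f\mid f\in\cB\}$, and fix $C$ and $j_0$. By \eqref{eq:sizes}, there exists $R_*\geq j_0$ with the following property. For each real $R\geq R_*$ and each large integer $n$, the point $G_f^{-n}(x_f)$ is defined and
\begin{equation}\label{eq:small}
  |G_f^{-n}(x_f)|<r_0\qquad\text{if }f\in\cB,\ |\Im\Theta(f)|\leq1,\ \Re\Theta(f)\geq n+R.
\end{equation}
Here the modulus is taken in the coordinate $z$. We also require that $R-C\log R>R_0$ for all $R\geq R_*$.

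\subsection{A Path of Hyperbolic Polynomials}

\begin{prop}\label{prop:fn}
Let $R\geq R_*$. For each large integer $n$, there exists $f_n\in\cS\cap\cB$ that lies in $H$ and satisfies
$$
  \Theta(f_n)=n+R-\frac in,\qquad y(f_n)=G_{f_n}^{-n}(x_{f_n}).
$$
\end{prop}
\begin{proof}
When $\omega(f)=0$, the map $G_f^{-1}$ decreases $\Re W$ by at least $\frac12$ on $\Pi^-$. By (B2), we can therefore take $n$ so large that $G_f^{-n}(\gamma_f)\subset\{|z|<r_0\}$ for all $f\in\cB$ with $\omega(f)=0$. We also ask that \eqref{eq:small} holds and that $2\pi/n<r_0$. By compactness, there exists $\eta\in(0,2\pi/(n+R+1))$ such that $G_f^{-n}$ is defined on $\gamma_f$ and
\begin{equation}\label{eq:small2}
  G_f^{-n}(\gamma_f)\subset\{|z|<r_0\}\qquad\text{if }f\in\cB,\ |\omega(f)|\leq\eta.
\end{equation}
By Proposition~\ref{prop:gstar}, there is a point of $\cS\cap\cB$ that lies in $H$, at which $y=0$ and $\omega$ has a real value $\omega_1\in(-\eta,0)$. We move this point in two steps.

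\medskip
\noindent\textbf{Moving the critical orbit.} For $f\in\cB$ and $u\in[0,1]$, consider the $d$ equations
$$
  f\in\cS,\qquad\omega(f)=\omega_1,\qquad y(f)=G_f^{-n}(\gamma_f(u)).
$$
Our point is a solution for $u=0$. By \eqref{eq:r0} and \eqref{eq:small2}, no solution lies on $\partial\cB$, so the solutions form a compact set in the interior of $\cB$. For each solution, $c_2$ lands on a point of $\gamma_f$. By (B3), both $c_1$ and $c_2$ are attracted by the cycle of $\alpha$, so $f$ is hyperbolic. Lemma~\ref{lem:cont} gives a solution in $H$ for $u=1$, that is, with $y(f)=G_f^{-n}(x_f)$.

\medskip
\noindent\textbf{Moving the multiplier.} This solution has $\Theta=-2\pi i/|\omega_1|$. Let $\Theta_u$ be the following path in the lower half-plane. It starts at this value and follows the circle $|\Theta|=2\pi/|\omega_1|$ until $\Re\Theta>0$ and $\Im\Theta=-1/n$. It then moves horizontally to the left until it reaches $n+R-i/n$. Consider the equations
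$$
  f\in\cS,\qquad\omega(f)=2\pi i/\Theta_u,\qquad y(f)=G_f^{-n}(x_f).
$$
For $f\in\cB$ satisfying the second equation, the point $G_f^{-n}(x_f)$ is defined and has modulus less than $r_0$. This follows from \eqref{eq:small2} along the circle and from \eqref{eq:small} along the segment. Since also $|\omega|<r_0$, the solutions again form a compact set in the interior of $\cB$.

For each solution, $0<|\lambda|<1$ and $c_2$ lands on $x_f$, hence on $c_1$. So it is hyperbolic by Lemma~\ref{lem:onefree}. Lemma~\ref{lem:cont} now gives $f_n$.
\end{proof}

\begin{cor}\label{cor:g}
A subsequence of $(f_n)$ converges to a point $g\in\cS\cap\cB$ such that $\omega(g)=0$, $y(g)\in\Pi^+$ and
\begin{equation}\label{eq:limit}
  \Phi_g^+(y(g))-R=\Phi_g^-(x_g).
\end{equation}
\end{cor}
\begin{proof}
Take a convergent subsequence, with limit $g$. Clearly $\omega(g)=0$. We apply Lemma~\ref{lem:transit} with $j=n$, for which $\mu_n=R$. The time of $y(f_n)$ is within $C\log R$ of $R-i/n$. Hence $y(g)$ has a finite coordinate $W$, with $|W-R|\leq C\log R$, and it lies in $\Pi^+$.

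For each fixed $j\geq0$ we have $G_{f_n}^{\,n-j}(y(f_n))=G_{f_n}^{-j}(x_{f_n})$. Proposition~\ref{prop:lavaurs} gives in the limit
$$
  \Psi_g\big(\Phi_g^+(y(g))-R-j\big)=G_g^{-j}(x_g).
$$
For large $j$ we can apply $\Phi_g^-$ to both sides, and we get \eqref{eq:limit}.
\end{proof}

\section{Local Connectivity of the Boundary}\label{sec:main}

\subsection{The Multiplier near the Limit Polynomial}

Let $g$ be given by Corollary~\ref{cor:g}. The component $H$ might a priori also approach $g$ through polynomials for which $\alpha(f)$ is repelling. We exclude this.

\begin{lem}\label{lem:nonrep}
We have $|\lambda(f)|\leq1$ for all $f\in\Hbar$ close enough to $g$.
\end{lem}
\begin{proof}
By (B3) and Corollary~\ref{cor:g}, the critical points $c_1$ and $c_2$ of $g$ lie in the parabolic basin. The others land on $\alpha$ or on superattracting cycles. By Theorem~\ref{theo:fatou}, these superattracting cycles and the cycle of $\alpha$ are the only nonrepelling cycles of $g$ in $\C$.

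The superattracting cycles continue to attracting cycles of all nearby polynomials. The polynomial $f_n$ has exactly one more attracting cycle, namely that of $\alpha(f_n)$, and its period is $\ell$. The list of periods is constant on $H$. Hence every $f\in H$ near $g$ has exactly one more attracting cycle, and its period is $\ell$.

As $f\to g$, this cycle can only accumulate on nonrepelling cycles of $g$. It stays away from the superattracting ones, since fixed neighbourhoods of these lie in the basins of their continuations. So it contains a fixed point of $f^\ell$ close to $\alpha(g)$, which can only be $\alpha(f)$ because $\lambda_0\neq1$. Thus $|\lambda|<1$ on $H$ near $g$, and the lemma follows by continuity.
\end{proof}

\subsection{The Main Theorems}

\begin{theo}[Failure of Local Connectivity]\label{theo:main}
Let $H\subset\PP_d$ be a bounded hyperbolic component in which a cycle of period $\ell$ attracts at least two critical points. Let $\lambda_0$ be a root of unity of order at least $3$. Then $\partial H$ contains uncountably many polynomials, each with a cycle of period $\ell$ and multiplier $\lambda_0$, at which neither $\Hbar$ nor $\partial H$ is locally connected.
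\end{theo}
\begin{proof}
Fix $R\geq R_*$, and let $f_n\to g$ be the subsequence of Corollary~\ref{cor:g}. Then $g\in\partial H$. Put
$$
  \xi=\Phi_g^+(y(g)),\qquad D'=D-\xi.
$$
By \eqref{eq:limit} and (B4), we have $-R\in D'$ and $\Im\xi>h$. By point~1 of Proposition~\ref{prop:pocket} and (B4), it follows that
\begin{equation}\label{eq:wall}
  \Psi_g(\xi+\sigma)\notin K(g)\qquad\text{if }\sigma\in\partial D'\text{ and }\Im\sigma\geq0.
\end{equation}

\medskip
\noindent\textbf{The boundary of the pocket is avoided.} We claim that there are a ball $\cV\subset\PP_d$ centred at $g$ and an integer $n_0$ such that
$$
  n-\Theta(f)\notin\partial D'\qquad\text{for all }n\geq n_0\text{ and all }f\in\Hbar\cap\cV\text{ with }\omega(f)\neq0.
$$
Otherwise, we find $p_i\to g$ in $\Hbar$ and integers $n_i\to\infty$ such that $n_i-\Theta(p_i)$ converges to some $\sigma\in\partial D'$. By Lemma~\ref{lem:nonrep}, $\Im\sigma\geq0$.

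Choose critical points of the $p_i$ that converge to the critical point $c_2$ of $g$, and let $y_i$ be their images by $p_i^k$. Then $y_i\to y(g)\in\Pi^+$. Since $p_i\in\Hbar$, its critical orbits are bounded, so $G_{p_i}^{\,n_i}(y_i)\in K(p_i)$. By Proposition~\ref{prop:lavaurs}, these points converge to $\Psi_g(\xi+\sigma)$, which therefore lies in $K(g)$. This contradicts \eqref{eq:wall}.

\medskip
\noindent\textbf{The closure.} For large $n$, the M\"obius map $\sigma\mapsto2\pi i/(n-\sigma)$ sends $D'$ to a bounded open set $\Omega_n$ that does not contain $0$. By the claim, $\omega$ takes no value in $\partial\Omega_n$ on $\Hbar\cap\cV$. Hence
$$
  Z_n=\{f\in\Hbar\cap\cV\mid\omega(f)\in\Omega_n\}
$$
is open and closed in $\Hbar\cap\cV$, and it does not contain $g$. For large $n$ it contains $f_n$, because $n-\Theta(f_n)=-R+i/n\in D'$. So $f_n$ is not in the component of $g$ in $\Hbar\cap\cV$, although $f_n\to g$. Thus $\Hbar$ is not locally connected at $g$.

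\medskip
\noindent\textbf{The boundary.} Let $f_n'$ be the first point of $\partial H$ on the segment from $f_n$ to $g$. The segment from $f_n$ to $f_n'$ lies in $\Hbar\cap\cV$, so $f_n'\in Z_n$. Since $f_n'\to g$, the boundary $\partial H$ is not locally connected at $g$ either.

\medskip
Finally, by \eqref{eq:limit}, the marked polynomial $g$ determines the real number $R\geq R_*$. A polynomial has only finitely many markings in $\cS$, so we obtain uncountably many polynomials $g$.
\end{proof}

\begin{theo}[Dichotomy]\label{theo:dichotomy}
Let $d\geq2$ and let $H\subset\PP_d$ be a bounded hyperbolic component. The following are equivalent:
\begin{description}
  \item[(1)] $H$ is of disjoint type;
  \item[(2)] $H$ is a semialgebraic subset of $\C^{d-1}\simeq\mathbb R^{2d-2}$;
  \item[(3)] $\partial H$ is locally connected;
  \item[(4)] $\Hbar$ is locally connected.
\end{description}
\end{theo}
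\begin{proof}
That (1) implies (2) is Milnor's observation \cite{M3}. If $H$ is of disjoint type, its polynomials have $d-1$ attracting cycles. The set of all polynomials with $d-1$ distinct attracting cycles of the same periods is semialgebraic, by the Tarski--Seidenberg theorem. It is a union of hyperbolic components, by Theorem~\ref{theo:fatou}. So $H$ is one of its connected components, and is semialgebraic.

If $H$ is semialgebraic, then $\Hbar$ and $\partial H$ are compact semialgebraic sets. They can be triangulated \cite{BCR}, which gives (3) and (4). By Theorem~\ref{theo:main}, each of (3) and (4) implies (1).
\end{proof}

\section{Applications}\label{sec:app}

\subsection{The Component of $z^d$}

In the component of $z^d$, a single fixed point attracts all $d-1$ critical points. Theorem~\ref{theo:main} applies with $\ell=1$.

\begin{cor}
For every $d\geq3$, the hyperbolic component of $z^d$ has a boundary and a closure that are not locally connected. The multipliers of the indifferent fixed points of the polynomials where local connectivity fails are dense in the unit circle.
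\end{cor}

In particular, already for $d=3$, the closure of this component is not a topological manifold with boundary.

\subsection{Parametrizations of the Closure}

A continuous image in $\PP_d$ of a compact locally connected metric space is locally connected. Hence the description of $H$ as a cell cannot be carried to the boundary, whichever parametrization is used.

\begin{cor}
Let $H$ be a bounded hyperbolic component that is not of disjoint type. Then $\partial H$ is not a continuous image of a sphere, and no homeomorphism from an open ball onto $H$ extends continuously to the closed ball. More generally, Milnor's parametrization of $H$ by Blaschke products does not extend continuously to any locally connected metrizable compactification of the model space.
\end{cor}

\begin{rem}
The proof lets the multiplier approach $\lambda_0$ tangentially to the unit circle, so that $\Im\Theta$ stays bounded. This is impossible when the cycle is kept superattracting, as in \cite{CWY}. It is also impossible for a cycle of odd period of an antiholomorphic polynomial, whose second return has a real multiplier, as in \cite{MNS} and \cite{GR}. So the tame boundaries found in those two settings are consistent with Theorem~\ref{theo:dichotomy}.
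\end{rem}

\begin{thebibliography}{99}

\bibitem{BCR}
J.~Bochnak, M.~Coste and M.-F.~Roy.
\newblock {\em Real Algebraic Geometry}. Springer, 1998.

\bibitem{BH}
B.~Branner and J.H.~Hubbard.
\newblock The iteration of cubic polynomials. Part I: The global topology of parameter space.
\newblock {\em Acta Math.}, 160:143--206, 1988.

\bibitem{CWY}
J.~Cao, X.~Wang and Y.~Yin.
\newblock Boundaries of capture hyperbolic components.
\newblock Preprint, 2022.

\bibitem{Do}
A.~Douady.
\newblock Does a Julia set depend continuously on the polynomial?
\newblock In {\em Complex Dynamical Systems}, volume~49 of {\em Proc. Sympos. Appl. Math.}, pages 91--138. Amer. Math. Soc., 1994.

\bibitem{DH}
A.~Douady and J.H.~Hubbard.
\newblock {\em \'Etude dynamique des polyn\^omes complexes, I et II}.
\newblock Publications Math\'ematiques d'Orsay, 1984--1985.

\bibitem{EY}
A.~Epstein and M.~Yampolsky.
\newblock Geography of the cubic connectedness locus: intertwining surgery.
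\newblock {\em Ann. Sci. \'Ecole Norm. Sup.}, 32:151--185, 1999.

\bibitem{EL}
A.~Eremenko and G.~Levin.
\newblock Periodic points of polynomials.
\newblock {\em Ukrainian Math. J.}, 41:1258--1262, 1989.

\bibitem{GWW}
Y.~Gao, X.~Wang and Y.~Wang.
\newblock Boundaries of the bounded hyperbolic components of polynomials.
\newblock Preprint, 2025.

\bibitem{GR}
J.~Godin and C.~Rousseau.
\newblock Analytic classification of generic unfoldings of antiholomorphic parabolic fixed points of codimension~1.
\newblock arXiv:2105.10348, 2021.

\bibitem{Ha}
W.K.~Hayman.
\newblock {\em Subharmonic Functions, Volume 2}. Academic Press, 1989.

\bibitem{HS}
J.H.~Hubbard and D.~Schleicher.
\newblock Multicorns are not path connected.
\newblock In {\em Frontiers in Complex Dynamics}, pages 73--102. Princeton Univ. Press, 2014.

\bibitem{IM}
H.~Inou and S.~Mukherjee.
\newblock Non-landing parameter rays of the multicorns.
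\newblock {\em Invent. Math.}, 204:869--893, 2016.

\bibitem{La}
P.~Lavaurs.
\newblock {\em Syst\`emes dynamiques holomorphes: explosion de points p\'eriodiques paraboliques}.
\newblock Thesis, Universit\'e Paris-Sud, 1989.

\bibitem{Lu}
Y.~Luo.
\newblock On geometrically finite degenerations I: boundaries of main hyperbolic components.
\newblock Preprint, 2021.

\bibitem{MRR}
P.~Marde{\v s}i{\'c}, R.~Roussarie and C.~Rousseau.
\newblock Modulus of analytic classification for unfoldings of generic parabolic diffeomorphisms.
\newblock {\em Moscow Math. J.}, 4:455--502, 2004.

\bibitem{M1}
J.~Milnor.
\newblock {\em Dynamics in One Complex Variable}, third edition. Princeton Univ. Press, 2006.

\bibitem{M2}
J.~Milnor.
\newblock Hyperbolic components (with an appendix by A.~Poirier).
\newblock In {\em Conformal Dynamics and Hyperbolic Geometry}, volume 573 of {\em Contemp. Math.}, pages 183--232. Amer. Math. Soc., 2012.

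\bibitem{M3}
J.~Milnor.
\newblock Hyperbolic component boundaries.
\newblock Lecture slides, 2014.

\bibitem{MNS}
S.~Mukherjee, S.~Nakane and D.~Schleicher.
\newblock On multicorns and unicorns II: bifurcations in spaces of antiholomorphic polynomials.
\newblock {\em Ergodic Theory Dynam. Systems}, 37:859--899, 2017.

\bibitem{Ro}
C.~Rousseau.
\newblock Generic unfolding of an antiholomorphic parabolic point of codimension~$k$.
\newblock arXiv:2301.11684, 2023.

\bibitem{Sh}
M.~Shishikura.
\newblock Bifurcation of parabolic fixed points.
\newblock In {\em The Mandelbrot Set, Theme and Variations}, pages 325--363. Cambridge Univ. Press, 2000.

\bibitem{TY}
L.~Tan and Y.~Yin.
\newblock Local connectivity of the Julia set for geometrically finite rational maps.
\newblock {\em Sci. China Ser. A}, 39:39--47, 1996.

\end{thebibliography}

\end{document}
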